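# Permutation problems and the TSP in polynomial space: breaking the $4^n$ barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds a shortest maximal chain in the Boolean lattice $2^{[n]}$, with arbitrary arc lengths supplied by an oracle, in time $O(3.88^n)$ and polynomial space. This improves the $4^n$ divide-and-conquer bound of Gurevich and Shelah (1987) for all min-sum and min-max permutation problems of constant degree. In particular, it answers the long-standing question of whether the traveling salesman problem (TSP) with arbitrary weights can be solved in time $(4-\varepsilon)^n$ and polynomial space.

The algorithm rests on a dichotomy. At each level near the middle of the lattice, either the remainder of the optimal chain can be found quickly from its prefix, or the prefix can be recomputed quickly from a hint of polynomial size.

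We also prove the 1987 conjecture of Lonc and Rival on fibres in the Boolean lattice. For every $n$, the smallest family meeting all maximal antichains has exactly $2^{\lfloor n/2\rfloor}+2^{\lceil n/2\rceil}-1$ members.

## 1 Introduction

The TSP is the best-known example of a *permutation problem*: we seek an ordering of $n$ elements, and the cost of each step depends on the set of elements already placed and on the last few of them. Two classical algorithms solve all such problems. The dynamic program of Bellman [Bel62] and Held and Karp [HK62] takes $O^*(2^n)$ time and space. The divide-and-conquer of Gurevich and Shelah [GS87], which follows Savitch [Sav70], takes $O^*(4^n)$ time and polynomial space. (Throughout, $O^*$ hides factors polynomial in $n$.)

Between these extremes there has been steady progress. For time $\mathcal T^n$ and space $\mathcal S^n$, Koivisto and Parviainen [KP10] obtained $\mathcal T\mathcal S<4$. Ameli, Nederlof, and Wang [ANW26] and Dallant and Kozma [DK26] lowered the product using small set systems with many maximal chains. Andoni, Dallant, Kozma, and Yu [ADKY26] then found the limit of this method, $\mathcal T\mathcal S\approx3.1819$. All these improvements need exponential space, and they leave open the question:

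> **Can the base 4 be improved in polynomial space?**

For the TSP, the question is posed in [ADKY26] and in Nederlof's survey [Ned26]. Kozma and Tan [KT26] recently obtained base $2\sqrt2$ for two problems on posets, and note that no improvement is known in general.

More is known when the weights are small. Inclusion–exclusion solves the TSP in polynomial space and in time $O^*(2^n)$ times the largest integer weight, up to logarithmic factors [Kar82, LN10]. Building on the recently announced subexponential algorithms for 3-SAT, Koana, Kumabe, and Nederlof [KKN26] decide Hamiltonicity in time $2^{o(n)}$ and polynomial space; see also [ALSX26]. The sparsification steps of these two papers extend to weighted graphs, so their route may well give faster algorithms for the TSP itself. It cannot work for permutation problems with black-box costs, where any algorithm must examine every set of the middle layer.

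**Our contribution.** We answer the question affirmatively, with base $3.88$. The algorithm is deterministic, treats the costs as a black box, and only adds and compares them. We also determine the minimum size of a fibre in the Boolean lattice, another problem left open in [ADKY26].

### 1.1 The lattice problem

Let $Q$ be a set of $n^{O(1)}$ *states*. A *lattice network* has a node $(X,q)$ for every $X\subseteq[n]$ and $q\in Q$. Its arcs go from $(X,q)$ to $(X\cup\{v\},q')$, where $v\notin X$. An oracle tells us whether a given arc is present and, if so, its length.

We count an oracle call, and an addition or comparison of lengths, as one step. If the lengths are integers computable in polynomial time, the bit complexity is larger by a factor polynomial in the input size.

**Theorem 1.1.** *A shortest path between two given nodes of a lattice network can be found deterministically in time $O(3.88^n)$ and space $n^{O(1)}$.*

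The unweighted case with $|Q|=1$ is the Hypercube Path problem of [ABI+19].

**Corollary 1.2.** *Fix $d\ge1$. For polynomial-time computable integer costs $c_j$, a permutation $\pi$ of $[n]$ that minimizes the sum, or the maximum, of*
$$c_j\bigl(\{\pi_1,\dots,\pi_j\},\ \pi_{\max(1,j-d+1)},\dots,\pi_j\bigr),\qquad j=1,\dots,n,$$
*can be found in polynomial space and in time $3.88^n$ times a polynomial in the input size. In particular, this holds for the TSP with arbitrary, possibly asymmetric, distances.*

To see this, let the state record the last $d-1$ elements, omit the inconsistent arcs, and try all final states. For the maximum, use binary search on a threshold and omit the arcs that exceed it. The TSP is the case $d=2$, once the home city is fixed. The case $d=1$ includes cutwidth, minimum linear arrangement, weighted feedback arc set, and the other vertex ordering problems for which [BFK+12] gave the polynomial-space bound $O^*(4^n)$.

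### 1.2 The heavy–light dichotomy

Consider nodes $x,s,y$ at levels $n/3$, $n/2$, and $2n/3$ of a path. There are about $2^n$ choices for $s$ and about $3^n$ for the pair $(x,y)$. Say that $y$ *continues* $(x,s)$ if the shortest path from $x$ to $y$ passes through $s$. Each pair $(x,y)$ has one such $s$. Put $\beta=(3/2)^{n/2}$, and consider the pair $(x,s)$ on the optimal path.

- Suppose it has at most $\beta$ continuations. Given the first half of the path, we can then find the second half by solving $\beta$ subproblems of size $n/3$. Over all $s$, this makes $2^n\beta=6^{n/2}$ subproblems.
- Otherwise, it is one of at most $3^n/\beta=6^{n/2}$ pairs with many continuations. We can then find the first half by solving one subproblem of size $n/3$ for each such pair.

This suggests the recurrence $T(n)=6^{n/2}\,T(n/3)$, which has base $6^{3/4}\approx3.83$.

There are three obstacles. We must test continuations cheaply. We must recognize pairs with many continuations without trying every $y$. Finally, each case speeds up only one half of the path. We remove these obstacles in §§3, 4, and 5 respectively, at a small loss in the base.

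### 1.3 A further result

A *fibre* of $2^{[n]}$ is a family that meets every maximal antichain. Let $\mathrm{MF}_n$ be the minimum size of a fibre. The *cone* of a set $S$ consists of the $2^{|S|}+2^{n-|S|}-1$ sets comparable with $S$. It is a fibre, since an antichain that avoids it can be extended by $S$.

Lonc and Rival [LR87] conjectured that the cones of middle sets are optimal. Duffus, Sands, and Winkler [DSW90] proved $\mathrm{MF}_n=\Omega(1.25^n)$, and Łuczak proved $\Omega(2^{n/3})$; see [DS01]. The best previous bound, $2^{0.37586n}$, is from [ADKY26], where it is also shown that counting maximal chains cannot give more than $2^{0.38531n}$. We count comparable pairs instead, and obtain the exact answer.

**Theorem 1.3.** *For every $n\ge1$,*
$$\mathrm{MF}_n=2^{\lfloor n/2\rfloor}+2^{\lceil n/2\rceil}-1.$$
*The fibres of this size are exactly the cones of sets of size $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$.*

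**Structure of the paper.** In §2 we fix notation. In §3 we give the two procedures behind the dichotomy, and in §4 we construct the samples that one of them needs. We prove Theorem 1.1 in §5. Theorem 1.3 is proved in §6, which can be read independently. Open questions are in §7.

## 2 Preliminaries

**Unique shortest paths.** We may assume that all arcs are present and that distinct paths with the same endpoints have distinct lengths. Indeed, number the nodes from $0$ to $K-1$, where $K=2^n|Q|$. For an arc entering the node $(X,q)$ with number $i$, replace its length $c$ by the triple $(0,c,iK^{|X|})$. If the arc is missing, use $(1,0,iK^{|X|})$.

Triples are added coordinatewise and compared lexicographically. The last coordinate of the length of a path has polynomially many bits, and its digits in base $K$ list the nodes entered by the path. A shortest path for the new lengths is a shortest path of the original network, if one exists.

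Write $x\prec y$ if the set of node $x$ is a proper subset of the set of node $y$. The *span* of the pair is the difference between the sizes of these sets. Let $\mathrm{SP}(x,y)$ be the shortest path from $x$ to $y$, and let $\operatorname{dist}(x,y)$ be its length. Concatenation of paths is written with a dot.

**The recursion.** The algorithm computes $\mathrm{SP}(a,b)$ recursively. Let $T(r)\ge1$ be its worst-case time on pairs of span $r$. For $r<20$ it tries all paths, which takes polynomial time. For $r\ge20$, set
$$\mu=0.1615,\qquad \sigma=0.4884,\qquad \tau=1.955,$$
$$m=\lfloor\mu r\rfloor,\qquad k_0=\lfloor\sigma r\rfloor,\qquad k_1=r-k_0,\qquad R=|Q|\binom{2m}{m}.$$

For $0<j<r$, *level* $L_j$ consists of the nodes $z$ with $a\prec z\prec b$ such that $(a,z)$ has span $j$. Each $k$ with $k_0\le k<k_1$ has a positive integer *budget*
$$\beta_k=2^{\lceil 0.2925\,r+\tau(k-r/2)\rceil}.$$

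All recursive calls will have span $m$, $k_0$, $k-m$, or $r-k-m$. Each of these lies between $1$ and $r/2$.

The nodes of a level that lie between two given nodes are ordered lexicographically. We can pass between a node and its position in this order in polynomial time.

## 3 Extending and recovering prefixes

Throughout this section, fix $k$ with $k_0\le k<k_1$.

### 3.1 The radius of a midpoint

Let $x\in L_{k-m}$ and $y\in L_{k+m}$, with $x\prec y$. Exactly $R$ nodes of $L_k$ lie between them. List these in order as $z_1,\dots,z_R$, and put
$$g_i=\operatorname{dist}(x,z_i)+\operatorname{dist}(z_i,y).$$
The values $g_i$ are distinct. Define the *radius* of $z_i$ by
$$W(x,z_i,y)=\min\{|i-j|:\ g_j<g_i\},$$
with the value $R$ if there is no such $j$.

Certifying that a midpoint is the best one is expensive, but most midpoints are refuted quickly. The argument is the one used for leader election on a ring [HS80] and for finding nearest larger neighbors [ABK09].

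**Lemma 3.1.** *For $x,y$ as above and $s\in L_k$ with $x\prec s\prec y$, the following hold.*

1. *$W(x,s,y)=R$ if and only if $s$ lies on $\mathrm{SP}(x,y)$.*
2. *$W(x,s,y)$ can be computed in time $O^*(W(x,s,y)\,T(m))$.*
3. *$\sum_{i=1}^R W(x,z_i,y)\le2R(1+\ln R)=O^*(R)$.*

*Proof.* Part 1 holds because $|i-j|<R$ for all $i,j$.

For part 2, let $s=z_i$. Evaluate $g_i,g_{i\pm1},g_{i\pm2},\dots$ until a value below $g_i$ appears or the list is exhausted. This takes at most $2W(x,s,y)+1$ evaluations, each of which makes two calls of span $m$.

For part 3, suppose that distinct $z_i,z_j$ both have radius at least $t$. One of $g_i,g_j$ is smaller than the other, so $|i-j|\ge t$. Hence at most $\lceil R/t\rceil\le2R/t$ nodes have radius at least $t$. Sum over $t=1,\dots,R$. ∎

### 3.2 From a prefix to a full path

The first procedure receives a path $P$ from $a$ to a node $s\in L_k$.

> **Forward$_k(P)$.** Let $x$ be the node of $P$ in $L_{k-m}$. Visit the nodes $y\in L_{k+m}$ with $s\prec y$ in order. For each:
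>
> 1. Compute $W(x,s,y)$.
> 2. If it equals $R$, report the path $P\cdot\mathrm{SP}(s,y)\cdot\mathrm{SP}(y,b)$.
> 3. If the radii computed so far sum to at least $\beta_kR$, declare $P$ *heavy* and stop.
>
> If the list is exhausted without stopping, declare $P$ *light*.

**Lemma 3.2.** *Forward$_k(P)$ takes time $O^*\bigl(\beta_k(R\,T(m)+T(r-k-m))\bigr)$. If $P$ is a light prefix of $\mathrm{SP}(a,b)$, then $\mathrm{SP}(a,b)$ is reported.*

*Proof.* The computed radii are positive integers with sum less than $(\beta_k+1)R$. In particular, at most $\beta_k$ of them equal $R$. The time bound follows from Lemma 3.1(2).

If $P$ is a light prefix of $\mathrm{SP}(a,b)$, the procedure visits the node $y$ of this path in $L_{k+m}$. Subpaths of shortest paths are shortest, so $W(x,s,y)=R$ and the reported path is $\mathrm{SP}(a,b)$. ∎

### 3.3 From a node to its prefix

The second procedure receives a node $s\in L_k$. It uses a *sample* $J_k\subseteq L_{k+m}$ with a polynomial-time membership test. It is essential that the sample is the same for all $s$.

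> **Backward$_k(s)$.** For each $x\in L_{k-m}$ with $x\prec s$, compute
> $$Z(x,s)=\sum_{y\in J_k,\ s\prec y}W(x,s,y).$$
> If $Z(x,s)\ge R$, form the path $\mathrm{SP}(a,x)\cdot\mathrm{SP}(x,s)$. Return the shortest path formed, if any.

**Lemma 3.3.** *Let $\delta=|J_k|/|L_{k+m}|$. Running Backward$_k(s)$ once for every $s\in L_k$ takes total time*
$$O^*\Bigl(3^rR+\delta\,3^r\bigl(R\,T(m)+T(k-m)\bigr)\Bigr).$$
*If the node $x$ of $\mathrm{SP}(a,s)$ in $L_{k-m}$ satisfies $Z(x,s)\ge R$, then Backward$_k(s)$ returns $\mathrm{SP}(a,s)$.*

*Proof.* There are at most $3^r|Q|^2$ pairs $x\prec y$ in $L_{k-m}\times L_{k+m}$. Listing all triples $x\prec s\prec y$ and testing whether $y\in J_k$ therefore takes time $O^*(3^rR)$.

Every $y\in L_{k+m}$ belongs to the same number of pairs, so exactly a $\delta$ fraction of the pairs have $y\in J_k$. Exchanging the order of summation and applying Lemma 3.1(3), we get
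$$\sum_{x\prec s}Z(x,s)=\sum_{\substack{x\prec y\\ y\in J_k}}\ \sum_{s:\ x\prec s\prec y}W(x,s,y)=O^*(\delta\,3^rR).$$

By Lemma 3.1(2), all the radii are computed in time $O^*(\delta\,3^rR\,T(m))$. The same estimate shows that only $O^*(\delta\,3^r)$ pairs $(x,s)$ have $Z(x,s)\ge R$. Each of these causes one call of span $k-m$ and one of span $m$. This proves the time bound.

The last claim holds because $\mathrm{SP}(a,s)$ is then among the paths formed. ∎

## 4 Constructing a sample in polynomial space

We need a sample of density about $1/\beta_k$ that detects every heavy prefix. There are exponentially many prefixes and we cannot store them, but we can afford to generate them polynomially many times. The following lemma shows that this suffices. It uses standard polynomial hashing, as in [AGHP92], and fixes the hash functions one at a time by testing them on the input, in the manner of Nisan [Nis94].

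For a function $f$ and a set $J$, write $f(J)=\sum_{y\in J}f(y)$.

**Lemma 4.1.** *Let $U\subseteq\{0,1\}^\ell$ with $\ell\ge2$, and let $\beta$ be a positive integer. Suppose we have at most $2^\ell$ functions $f_i:U\to[0,1]$, each with $f_i(U)\ge\beta$, whose values have a common denominator at most $2^\ell$. A* pass *lists $U$ and then, for each $i$ in turn, lists the pairs $(y,f_i(y))$ with $f_i(y)\neq0$.*

*With $\ell^{O(1)}$ passes, $\ell^{O(1)}$ space, and $\ell^{O(1)}$ time per listed item, we can deterministically find $J\subseteq U$ such that*
$$|J|=O(\ell^5|U|/\beta)\qquad\text{and}\qquad f_i(J)\ge1\ \text{ for all }i.$$
*The set $J$ has a description of $\ell^{O(1)}$ bits, from which membership of any $y\in U$ can be tested in time $\ell^{O(1)}$.*

*Proof.* Let $q$ be the power of two with $16\ell^4\le q<32\ell^4$. If there are no functions, take $J=\varnothing$. Otherwise, if $\beta<2q$, take $J=U$. In the remaining case, put $t=\lfloor\log_2(\beta/(2q))\rfloor$. Since $\beta\le|U|$, we have $0\le t\le\ell$.

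We first describe a small family of ways to split $U$. Regard $y\in U$ as the coefficient vector of a polynomial $p_y$ over $\mathbb F_q$, of degree less than $\ell$. Fix a set $I\subset\mathbb F_q$ of size $q/2$. For $(u,v,w)\in\mathbb F_q^3$, let
$$H=H_{u,v,w}=\{y\in U:\ v\,p_y(u)+w\in I\}.$$

Choose $(u,v,w)$ uniformly. Conditioned on $u$, each event $y\in H$ has probability $1/2$, and two such events are independent unless $p_y(u)=p_{y'}(u)$. For $y\ne y'$ this equality has probability at most $\ell/q$, so the covariance of the two events is at most $\ell/(4q)$. Thus, for any $g:U\to[0,1]$ with $G=g(U)\ge q$,
$$\mathbb E\,g(H)=\frac G2,\qquad \operatorname{Var}g(H)\le\frac G4+\frac{\ell G^2}{4q}\le\frac{\ell G^2}{2q}.$$

Say that $H$ *bisects* $g$ if $|g(H)-G/2|\le G/(4\ell)$. By Chebyshev's inequality, this fails with probability at most $8\ell^3/q\le1/(2\ell)$. Put $\eta=1-1/(2\ell)$, and note that $\eta^t\ge1/2$. If $H$ bisects $g$, then both $g(H)$ and $g(U\setminus H)$ are at least $\eta G/2$.

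Now start with $J=\varnothing$, and call $i$ *uncovered* if $f_i(J)<1$. In one round we construct sets $U=U_0\supseteq U_1\supseteq\dots\supseteq U_t$. An uncovered index $i$ is *active at step $j$* if
$$f_i(U_j)\ge\beta(\eta/2)^j.$$
For $j\le t$, the right side is at least $q$. All uncovered indices are active at step $0$.

By averaging, some $H$ bisects $f_i\mathbf 1_{U_j}$ for at least an $\eta$ fraction of the indices active at step $j$. We find it by trying all $q^3$ choices, with one pass for each. A pass needs only a constant number of counters, because the functions are listed one after another. Let $U_{j+1}$ be the smaller of $U_j\cap H$ and $U_j\setminus H$. Every active index whose function was bisected remains active.

At step $t$, at least half of the uncovered indices are active, and these satisfy $f_i(U_t)\ge1$. Moreover,
$$|U_t|\le2^{-t}|U|\le4q|U|/\beta.$$
We add $U_t$ to $J$, which ends the round. After $\ell+1$ rounds no uncovered index remains. The set $J$ is described by at most $\ell(\ell+1)$ triples $(u,v,w)$, each with one bit recording the side taken. ∎

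## 5 The algorithm: Proof of Theorem 1.1

The algorithm moves through the levels $k_0,\dots,k_1$, as a dynamic program would. In place of a table for level $k$, it has a procedure Prefix$_k(s)$ that returns a path from $a$ to $s\in L_k$, or nothing. This path need not be shortest. Nodes for which nothing is returned are skipped.

> **Computing $\mathrm{SP}(a,b)$.**
>
> 1. Let Prefix$_{k_0}(s)$ be the recursive call $\mathrm{SP}(a,s)$.
> 2. For $k=k_0,\dots,k_1-1$:
>    - **(a)** For every $s\in L_k$, compute $P_s=\text{Prefix}_k(s)$ and run Forward$_k(P_s)$.
>    - **(b)** For each $s$ with $P_s$ heavy, let $x_s$ be the node of $P_s$ in $L_{k-m}$. Define $f_s(y)=W(x_s,s,y)/R$ if Forward$_k(P_s)$ visits $y$, and $f_s(y)=0$ otherwise. Obtain $J_k$ by applying Lemma 4.1 to these functions, with $U=L_{k+m}$ and $\beta=\beta_k$.
>    - **(c)** Let Prefix$_{k+1}(s')$ be the following procedure. Run Backward$_k(s)$ for every $s\in L_k$ with $s\prec s'$, append the arc $(s,s')$ to each returned path, and return the shortest result.
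> 3. For every $s\in L_{k_1}$, report $\text{Prefix}_{k_1}(s)\cdot\mathrm{SP}(s,b)$.
> 4. Return the shortest path reported.

In step 2(b) we take $\ell=n+\lceil\log_2|Q|\rceil$. The hypothesis $f_s(U)\ge\beta_k$ holds by the definition of a heavy path. The functions $f_s$ are never stored. To perform a pass, we list $U$ and repeat step 2(a), running Forward$_k$ a second time on each heavy path to list the values of $f_s$.

Note that Prefix$_{k+1}$ depends on the earlier levels only through the description of $J_k$. It never calls Prefix$_k$, so costs do not multiply from one level to the next.

**Lemma 5.1.** *The algorithm returns $\mathrm{SP}(a,b)$.*

*Proof.* By induction on the span, all recursive calls are correct. Every reported path goes from $a$ to $b$, so it suffices to show that $\mathrm{SP}(a,b)=(s_0,s_1,\dots,s_r)$ is reported.

Call $k$ *good* if Prefix$_k(s_k)=(s_0,\dots,s_k)$. Then $k_0$ is good. Suppose that $k<k_1$ is good.

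If $(s_0,\dots,s_k)$ is light, then step 2(a) reports $\mathrm{SP}(a,b)$, by Lemma 3.2.

If it is heavy, then $f_{s_k}(J_k)\ge1$, and hence $Z(s_{k-m},s_k)\ge R$. By Lemma 3.3, Backward$_k(s_k)$ returns $(s_0,\dots,s_k)$. The shortest path $(s_0,\dots,s_{k+1})$ is therefore among those considered by Prefix$_{k+1}(s_{k+1})$, so $k+1$ is good.

Consequently, either $\mathrm{SP}(a,b)$ is reported in step 2, or $k_1$ is good and it is reported in step 3. ∎

**Lemma 5.2.** *Let $r\ge20$ and $C\ge1$. If $T(j)\le C2^{\tau j}$ for all $j\le r/2$, then $T(r)=O^*(C2^{\tau r})$, where the hidden polynomial does not depend on $r$ or $C$.*

*Proof.* Both $k-m$ and $r-k-m$ are at least $(\sigma-\mu)r-1$. Also $R\le|Q|\,4^{\mu r}$, and
$$(2+\tau)\mu<0.639<\tau(\sigma-\mu).$$
It follows that
$$R\,T(m)+T(j)=O^*(C2^{\tau j})\qquad\text{for }j\in\{k-m,\ r-k-m\}.\tag{1}$$

There are polynomially many levels and passes. Evaluating Prefix$_{k+1}$ on all of $L_{k+1}$ calls Backward$_k(s)$ at most $r|Q|$ times for each $s$. Up to a polynomial factor, it is therefore enough to bound the following three costs.

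*The direct calls in steps 1 and 3.* These take time
$$O^*(2^rT(k_0))=O^*\bigl(C2^{(1+\tau\sigma)r}\bigr),$$
and $1+\tau\sigma<1.9549$.

*One call of Forward$_k$ for each node of $L_k$.* By Lemma 3.2 and (1), this takes time
$$O^*\bigl(C\,2^r\beta_k\,2^{\tau(r-k-m)}\bigr)=O^*\bigl(C2^{(1.2925+\tau(1/2-\mu))r}\bigr),$$
and $1.2925+\tau(1/2-\mu)<1.9543$.

*One call of Backward$_k$ for each node of $L_k$.* Lemma 4.1 gives $\delta=O^*(1/\beta_k)$. By Lemma 3.3, (1), and $\log_23<1.585$, this takes time
$$O^*\bigl(3^r4^{\mu r}+C\,3^r\beta_k^{-1}2^{\tau(k-m)}\bigr)=O^*\bigl(2^{1.908r}+C2^{(1.2925+\tau(1/2-\mu))r}\bigr).$$

In each case the coefficient of $r$ in the exponent is below $\tau=1.955$. ∎

*Proof of Theorem 1.1.* Correctness is Lemma 5.1. Let $p=n^{O(1)}$ bound both the time of the base case and the hidden factor in Lemma 5.2. Induction gives $T(r)\le p^{1+\lfloor\log_2r\rfloor}2^{\tau r}$. Since $2^{1.955}<3.878$, the running time is at most
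$$n^{O(\log n)}\,3.878^n=O(3.88^n).$$

An active call stores a constant number of paths and counters, the descriptions of its samples, and the workspace of Lemma 4.1. Of the reported paths, it keeps only the shortest so far. The recursion has depth $O(\log n)$, so the total space is polynomial. ∎

## 6 Fibres in the Boolean lattice: Proof of Theorem 1.3

Let $\mathcal F$ be a fibre of $2^{[n]}$. Define
$$\mathcal A=\{A:\ 2^A\subseteq\mathcal F\},\qquad \mathcal B=\mathcal F\setminus\mathcal A,\qquad a=|\mathcal A|,\qquad b=|\mathcal B|+1.$$
Thus $|\mathcal F|=a+b-1$. The family $\mathcal A$ is closed under taking subsets. It contains $\varnothing$, because $\{\varnothing\}$ is a maximal antichain.

**Lemma 6.1.** *For every $D\subseteq[n]$ with $D\notin\mathcal A$, there are $A\in\mathcal A$ and $B\in\mathcal B$ such that $A\subseteq B$, $B\setminus A=D$, and*
$$A\cup\{i\}\notin\mathcal A\quad\text{for all }i\in[n]\setminus B.\tag{2}$$

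*Proof.* Let $E=[n]\setminus D$. Consider the family consisting of

- the sets $A\cup D$, where $A$ is a maximal member of $\mathcal A\cap2^E$, and
- the minimal members $C$ of $2^E\setminus\mathcal A$.

Two sets of the same kind are incomparable. We have $A\cup D\not\subseteq C$ because $D\ne\varnothing$. We have $C\not\subseteq A\cup D$ because otherwise $C\subseteq A$ and so $C\in\mathcal A$. Hence the family is an antichain.

It is also maximal. A set $X$ lies below a set of the first kind if $X\cap E\in\mathcal A$, and above a set of the second kind otherwise.

No set $C$ of the second kind is in $\mathcal F$: all its proper subsets are in $\mathcal F$, so it would belong to $\mathcal A$. Therefore some $B=A\cup D$ is in $\mathcal F$. Since $D\notin\mathcal A$, we have $B\in\mathcal B$. The maximality of $A$ gives (2). ∎

Choose one pair $(A,B)$ for each $D\notin\mathcal A$. These pairs are distinct, so they form a bipartite graph $\Gamma$ between $\mathcal A$ and $\mathcal B$ with exactly $2^n-a$ edges. Hence $2^n-a\le a(b-1)$, that is,
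$$ab\ge2^n,\tag{3}$$
with equality exactly when $\Gamma$ is complete bipartite.

This already gives $|\mathcal F|\ge2^{n/2+1}-1$, the claimed bound for even $n$. For odd $n$ we classify the elements by their frequency, an idea used by Ellis and Sudakov [ES11] for families that generate $2^{[n]}$ by disjoint unions.

**Lemma 6.2.** *If $a+b\le2^{\lfloor n/2\rfloor}+2^{\lceil n/2\rceil}$, then $ab=2^n$.*

*Proof.* For even $n$, this follows from (3) and the AM–GM inequality.

Let $n=2k+1$ and $u=2^k$, so that $a+b\le3u$. Suppose for a contradiction that $ab>2u^2$. Then $a(3u-a)>2u^2$, and likewise for $b$. Hence
$$u<a<2u,\qquad u<b<2u,$$
and in particular $u\ge2$.

For $i\in[n]$, put
$$a_i=|\{A\in\mathcal A: i\in A\}|,\qquad b_i=1+|\{B\in\mathcal B: i\notin B\}|.$$
Exactly $2a_i$ members $A$ of $\mathcal A$ satisfy $A\cup\{i\}\in\mathcal A$, counting those that contain $i$. By (2), the degrees in $\Gamma$ satisfy
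$$\deg A\le b-b_i\ \text{ if }A\cup\{i\}\in\mathcal A,\qquad \deg B\le a-2a_i\ \text{ if }i\notin B.\tag{4}$$

Each of the $u^2$ sets $D$ that avoid $i$ either lies in $\mathcal A$, or corresponds to an edge with $i\in A$, or corresponds to an edge with $i\notin B$. Therefore
$$u^2\le(a-a_i)+a_i(b-b_i)+(b_i-1)(a-2a_i)=ab_i+a_i(b+1-3b_i).\tag{5}$$

Let $X=\{i: a_i\ge a/4\}$. We claim that on one side of $\Gamma$, all but at most $u-1$ vertices have degree at most $u-1$.

*Case 1: $|X|\ge k+1$.* Choose $Y\subseteq X$ of size $k+1$. It has $u-1$ proper supersets. By (4), every $B\in\mathcal B$ that does not contain $Y$ has degree at most $a/2<u$.

It remains to consider $Y$ itself, if $Y\in\mathcal B$. Let $c=|\mathcal A\cap2^Y|$. An edge $(A,Y)$ has $A\in\mathcal A\cap2^Y$ and $Y\setminus A\in2^Y\setminus\mathcal A$. Hence $\deg Y\le\min(c,2u-c)\le u$. If $\deg Y=u$, then $c=u$ and $(\varnothing,Y)$ is an edge. By (2), this gives $\mathcal A\subseteq2^Y$, so $a=u$, which is false. The claim thus holds for the side $\mathcal B$.

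*Case 2: $|X|\le k$.* Let $i\notin X$. If $3b_i\le b$, then (5) and $a_i<a/4$ give
$$u^2<\frac a4(b+1+b_i)\le\frac{ab}3+\frac a4\le\frac{3u^2}4+\frac u2\le u^2,$$
which is impossible. So $3b_i\ge b+1$, and (5) gives
$$b_i\ge u^2/a>2u-a\ge b-u.$$

By (4), every $A\in\mathcal A$ with $A\not\subseteq X$ has degree at most $u-1$. Such a set exists, since $a>u\ge2^{|X|}$. Hence $\{i\}\in\mathcal A$ for some $i\notin X$, and (4) gives $\deg\varnothing\le u-1$ as well. Only the nonempty subsets of $X$ remain, and there are at most $u-1$ of them. The claim thus holds for the side $\mathcal A$.

The sides of $\Gamma$ have $a$ and $b-1$ vertices, and both numbers are at least $u$. In either case, the claim bounds the number of edges by
$$(u-1)(a+b-u)\le2u^2-2u<2u^2-a.$$
But $\Gamma$ has exactly $2u^2-a$ edges, a contradiction. ∎

*Proof of Theorem 1.3.* Suppose $|\mathcal F|\le2^{\lfloor n/2\rfloor}+2^{\lceil n/2\rceil}-1$. By Lemma 6.2, we have $ab=2^n$, so $\Gamma$ is complete bipartite. Let $S$ be the union of the members of $\mathcal A$. Then every member of $\mathcal B$ contains $S$.

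We show that $\mathcal A=2^S$. This is clear if $S=\varnothing$. Otherwise, $\mathcal F$ contains a set of size $|S|-1$, because every layer is a maximal antichain. This set cannot lie in $\mathcal B$, so it is a member $S\setminus\{i\}$ of $\mathcal A$, with $i\in S$. As $\{i\}\in\mathcal A$ too, we get $2^{|S|-1}<a\le2^{|S|}$. Since $a$ divides $2^n$, it follows that $a=2^{|S|}$.

Now $|\mathcal B|=2^{n-|S|}-1$, so $\mathcal B$ consists of all proper supersets of $S$. Thus $\mathcal F$ is the cone of $S$, and the bound on its size forces $|S|\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$. ∎

## 7 Conclusion

We showed that the base $4$ of divide-and-conquer is not optimal for permutation problems in polynomial space, even when the costs are a black box. The schemes of [ANW26, DK26, ADKY26] choose their subproblems independently of the costs. Our algorithm uses comparisons to decide which subproblems to solve.

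We do not expect $3.88$ to be the best base. The true value for lattice networks lies between $2$ and $3.88$, and determining it is the main open question. Our method needs a total order on solutions, so it does not apply to counting paths or to arbitrary semirings. Finally, a quadratic quantum speedup of the algorithm would solve Hypercube Path in time $O(1.97^n)$ with polynomially many qubits. We have not proved such a speedup.
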